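\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\hc}{\mathbf{H}^2_{\mathbb{C}}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Triangle groups and chain links]{Complex hyperbolic triangle groups and Dehn fillings of chain links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $3\le p\le 9$ and $p\le q\le r\le\infty$, with $q\ge4$. We prove that a complex hyperbolic $(p,q,r)$ triangle group is discrete and faithful exactly when $I_1I_3I_2I_3$ is not elliptic. Together with the known case $q=3$, this is Schwartz's conjecture for all $p\le 9$. When $q<\infty$ and $p<r$, we identify the 3-manifold at infinity of the critical group $\Delta_{p,q,r;\infty}$ as an explicit Dehn filling of the chain link $C_p$. This proves the conjecture of Ma, Xie and Xu that $C_p$ is an ancestor of these manifolds, and the conjecture of Ma and Xie on fillings of the magic manifold.
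\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
A discrete subgroup of $\mathbf{PU}(2,1)$ acts properly on its region of discontinuity $\Omega\subset\partial\hc=S^3$. If the action there is free, the quotient is called the \emph{3-manifold at infinity}, and it is said to have a \emph{spherical CR-uniformization}. Many of the known hyperbolic examples come from triangle groups.

Let $3\le p\le q\le r\le\infty$, and let $T$ be the reflection group of a hyperbolic triangle with angles $\pi/p,\pi/q,\pi/r$. A \emph{complex hyperbolic $(p,q,r)$ triangle group} is a representation $\rho:T\to\mathbf{PU}(2,1)$ sending the generators to complex reflections $I_1,I_2,I_3$ whose mirrors meet at these angles. Thus $I_2I_3$, $I_3I_1$, $I_1I_2$ have orders $p,q,r$, where order $\infty$ means parabolic. These representations form a one-parameter family starting at the $\mathbb R$-Fuchsian one \cite{Pr}. Put $W_A=I_1I_3I_2I_3$ and $W_B=I_1I_2I_3$. The \emph{critical group} $\Delta_{p,q,r;\infty}$ is the one for which $W_A$ is parabolic.

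\begin{conj}[Schwartz \cite{SchICM}]\label{conj:S}
The representation $\rho$ is discrete and faithful if and only if neither $W_A$ nor $W_B$ is elliptic.
\end{conj}

The conjecture is known for ideal triangles \cite{GP,Sch01}, for sufficiently large $p$ \cite{Sch07}, for $(3,3,r)$ \cite{PWX,PW}, and for $(4,4,\infty)$ \cite{JWX}. See \cite{XZ} for the family $(p,\infty,\infty)$.

The manifold at infinity of the even subgroup of $\Delta_{p,q,r;\infty}$ has been found one family at a time. This was done for $(3,3,r)$ in \cite{DF,PW,Ac}, for $(3,4,\infty)$ and $(3,\infty,\infty)$ in \cite{MX21}, and for $(4,4,r)$ with $r\ge5$ in \cite{JWX,MX26}. Ma, Xie and Xu \cite{MXX} showed that $(4,\infty,\infty)$ gives the complement of the chain link $C_4=8^4_1$. They conjectured that $(p,\infty,\infty)$ gives $S^3-C_p$ for $3\le p\le9$, and these seven groups have since been treated by Quijas-Aceves \cite{QA}. The two further conjectures in \cite[Section 6]{MXX} concern groups in which both $q$ and $r$ vary.

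\begin{conj}[\cite{MX21,MXX}]\label{conj:MXX}\leavevmode
\begin{enumerate}
\item[(i)] The manifold at infinity for $\Delta_{3,q,r;\infty}$ is the filling of two cusps of the magic manifold $S^3-C_3$ with slopes $q-2$ and $r-2$.
\item[(ii)] For each $3\le p\le9$, filling $p-3$ cusps of $S^3-C_p$ gives a three-cusped hyperbolic manifold $N_p$ with the following property. For all $p<q<r$, the manifold at infinity for $\Delta_{p,q,r;\infty}$ is a filling of two cusps of $N_p$.
\end{enumerate}
\end{conj}

\subsection{Main results of the paper}
Write $C_p(s_1,\dots,s_p)$ for the filling of $S^3-C_p$ with slopes $s_j$ in cyclic order, with the conventions of Section \ref{sub:chain}. The symbol $*$ leaves a cusp unfilled, and $r-2$ means $*$ when $r=\infty$.

\begin{thm}\label{thm:mfd}
Let $3\le p\le9$ and $p\le q\le r$, with $4\le q<\infty$ and $p<r$. The 3-manifold at infinity of the even subgroup of $\Delta_{p,q,r;\infty}$ is
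\begin{align*}
&C_p(r-2,\,q-2,\,*,\,-2,\dots,-2) &&\text{if $q<r$ or $p=3$},\\
&C_p(q-2,\,q-2,\,*,\,-2,\dots,-2,\,*) &&\text{if $q=r$ and $p\ge4$}.
\end{align*}
\end{thm}

Conjecture \ref{conj:MXX} follows; see Section \ref{sec:picture}. Theorem \ref{thm:mfd} requires these groups to be discrete, and we prove this on the whole deformation interval.

\begin{thm}\label{thm:disc}
Let $3\le p\le9$ and $p\le q\le r\le\infty$, with $q\ge4$. A complex hyperbolic $(p,q,r)$ triangle group is discrete and faithful if and only if $W_A$ is not elliptic.
\end{thm}

Since $W_B$ has infinite order in $T$, Theorem \ref{thm:disc} and \cite{PWX,PW} give Conjecture \ref{conj:S} for all $p\le9$. Theorem \ref{thm:disc} does not extend to any $p\ge10$ uniformly in $q$ and $r$. We do not identify the manifolds at infinity of the six groups $\Delta_{p,p,p;\infty}$, $4\le p\le 9$.

We use the Dirichlet domain centred at the fixed point of $I_2I_3$, a choice mentioned and set aside in \cite{MXX}. We never determine its face lattice. Instead we show that the distance from any point to the orbit of the centre has only one local minimum. This is in the spirit of the descending links of \cite{BB}.

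We then follow the manifold at infinity from the $\mathbb R$-Fuchsian group to the critical one, and find that a knot is drilled out of a unit tangent bundle. That picture was proposed by Falbel, Guilloux and Will \cite{FGW}, and was studied for $(3,3,4)$ in \cite{MX23}. Treating the passage from parabolic to loxodromic as a Dehn filling goes back to \cite{Sch07,Ac}. The proofs are by hand. Decimals are values of explicit trigonometric expressions.

\textbf{Outline of the paper}: Section \ref{sec:back} fixes notation. Section \ref{sec:dir} proves Theorem \ref{thm:disc}. Section \ref{sec:top} locates the knot in the ideal boundary of the Dirichlet domain, and Section \ref{sec:mfd} proves Theorem \ref{thm:mfd}. Section \ref{sec:picture} returns to the conjectures.

\section{Background}\label{sec:back}

\subsection{The complex hyperbolic plane}
We use the ball model \cite{Go}, with the form $\langle z,z'\rangle=z_1\bar z_1'+z_2\bar z_2'-z_3\bar z_3'$. A variable point $z=(x,y)$ of the closed ball is lifted to $(x,y,1)$, and $o$ is the origin. Other interior points $u,v$ get lifts of norm $-1$, and we put $\cosh d(u,v)=|\langle u,v\rangle|$.

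The reflection with unit polar vector $\bn$ is $z\mapsto z-2\langle z,\bn\rangle\bn$. Its mirror $m$ satisfies $\sinh d(u,m)=|\langle u,\bn\rangle|$. Two mirrors meet in $\hc$, meet only on $S^3$, or are disjoint, according as $|\langle\bn,\bn'\rangle|$ is $<1$, $=1$ or $>1$. The product of the reflections is then elliptic, parabolic or loxodromic.

\subsection{Half-spaces}
Put $f_z(v)=|\langle z,v\rangle|$ and $H(v)=\{z\in\overline{\hc}: f_z(v)\le f_z(o)\}$. The \emph{wall} $\partial H(v)$ is the set where equality holds. Let $v$ be the image of $o$ under a reflection, and choose $\bn$ with third coordinate $h>0$. Then $v=o+2h\bn$ and
\begin{equation}\label{eq:H}
f_z(v)=|1-2hw|,\qquad H(v)=\{\Re w\ge h|w|^2\},\qquad\text{where } w=\langle z,\bn\rangle .
\end{equation}
So $H(v)$ is convex, and its complement is star-shaped about $o$. It meets a complex line $L$ through $o$ if and only if the mirror does. In that case $H(v)\cap\partial L$ is an arc centred on the direction of $L\cap m$. If two distinct walls meet in $\hc$, their intersection is a smooth disk \cite[Theorem 9.2.6]{Go}.

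\subsection{Chain links}\label{sub:chain}
Let $Z\subset S^3$ be a great circle. Its normal bundle has a parallel trivialization, so after choosing a sense of rotation each normal line has an angle in $\mathbb R/\pi\mathbb Z$. Cover $Z$ by $n\ge3$ arcs, each overlapping only its two neighbours. Along each arc choose a field of normal lines, the two lines being distinct on each overlap, and thicken the arc to a thin ribbon in that direction. The boundaries of the ribbons form a chain link.

Lift the angles to real functions $\vartheta_j$ with $0<\vartheta_{j+1}-\vartheta_j<\pi$ on the overlaps. After one turn around $Z$ the angle has increased by $\tau\pi$, with $\tau\in\mathbb Z$. The link depends only on $n$ and $\tau$, and we call it $C(n,\tau)$. The alternating chain link with $2n$ crossings is $C_n=C(n,0)$.

Orient $S^3$ so that consecutive components, oriented by the lifts $\vartheta_j$, have linking number $+1$. The product of the $n$ linking numbers is then $(-1)^\tau$. Slopes refer to meridians and Seifert longitudes. For $C_3$ this is the convention of \cite{MP}, in which slope $1$ gives the Whitehead link complement. We need the usual blow-down; compare \cite{MPR}.

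\begin{lem}\label{lem:blow}
Blowing down a component of $C(n+1,\tau)$ with slope $-1$ gives $C(n,\tau)$ and adds $1$ to the slopes of its two neighbours. The component then bounds a ribbon along the slightly extended new overlap, with angle between those of the two neighbours. Blowing down a component with slope $+1$ gives $C(n,\tau-1)$ and subtracts $1$ from the slopes of its neighbours.
\end{lem}

\begin{proof}
Arrange that the three ribbons have angles $0,\pi/2,\pi$. A full twist along the middle ribbon passes the tips of the other two through each other, so that they overlap with angle difference $\pi\mp\epsilon$. Their new linking number is minus the slope blown down, which decides the sign.
\end{proof}

\section{Combinatorics of the Dirichlet domain}\label{sec:dir}

\subsection{The representation}
From now on $3\le p\le9$ and $q\ge4$. Put
\[
\theta=\pi/p,\qquad S=\sin^2\theta,\qquad a=\sin^2(\pi/q),\qquad b=\sin^2(\pi/r).
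\]
Then $0\le b\le a\le\min(S,1/2)$ and $S\ge S_9:=\sin^2(\pi/9)=0.1169\dots$.

Let $J_\psi$ be the reflection in the line $L_\psi=\mathbb C(\cos\psi,\sin\psi)$, whose polar vector is $\mathbf e_\psi=(-\sin\psi,\cos\psi,0)$. Normalize $I_3=J_0$ and $I_2=J_{-\theta}$. Then $D=\langle I_2,I_3\rangle$ fixes $o$, and $W_A=I_1J_\theta$. Put $n=q$, $\vartheta=\pi/n$, $s=\sin\vartheta$ and $c=\cos\vartheta$. We may assume that the mirror $m_1$ of $I_1$ has polar vector
\[
\bn_1=(A,\,-ce^{-i\chi},\,h),\qquad A=\sqrt{h^2+s^2},\quad h\ge0,\quad 0\le\chi\le\pi .
\]
Set
\[
F(\psi)=|\langle\bn_1,\mathbf e_\psi\rangle|^2=|A\sin\psi+ce^{i\chi}\cos\psi|^2,\qquad G=1-F,\qquad C=1+2h^2.
\]
Then $G(0)=a$, and $G(-\theta)=b$ determines $\chi$. The Gram determinant of the three polar vectors is $-h^2S$, so $h$ parametrizes the family. Its largest value $h_0$ gives the $\mathbb R$-Fuchsian group, where $\chi=0$. Let $o_2=m_1\cap L_0$ and $o_3=m_1\cap L_{-\theta}$.

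\begin{lem}\label{lem:par}
$W_A$ is non-elliptic if and only if $h\ge h_c$, where
\[
h_c^2S=S+a-b/2-2aS.
\]
In that case $\chi\le\pi/2$, and $G(\omega)\le0$ for every reflection $J_\omega\in D-\{I_2,I_3\}$. If $q<\infty$, equality holds only when $h=h_c$, and then only for $J_\theta$ and, if $q=r$, for $J_{-2\theta}$.
\end{lem}

\begin{proof}
Write $G(\psi)=(1-h^2)/2+\nu\cos2(\psi-\psi_0)$ with $\nu\ge0$. Then
\[
G(\theta)=2S(1-h^2)+2G(0)\cos2\theta-G(-\theta)=2S(h_c^2-h^2).
\]
If $h\ge h_c$, then $G(0)\ge G(-\theta)\ge G(\theta)$, so we may take $\psi_0\in[-\theta/2,0]$. Now $G$ decreases with the distance from $\psi_0$ in $\mathbb R/\pi\mathbb Z$, which gives the claims on $G(\omega)$. Finally $G(-\theta)-G(\theta)=2cA\cos\chi\sin2\theta$.
\end{proof}

Assume $h\ge h_c$ from now on, and put $E=S(1-2a)+a/2+a^2$. Using $b\le a\le\min(S,1/2)$ we get
\begin{gather}
h^2S\ge\min(S,1/4),\qquad h^2+a+b\ge1,\qquad h^2S+ab\ge E,\label{eq:hb}\\
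E\ge a(3/2-a),\qquad (1-a)E\ge S_9,\label{eq:Eb}\\
\Theta:=(1+h^2)S-a-b+2ab\ \ge\ S-b/2.\label{eq:Th}
\end{gather}
By \eqref{eq:Eb}, the number $\Xi=4(1-a)E$ satisfies
\begin{equation}\label{eq:Xi}
\Xi>0.93,\ 0.80,\ 0.67,\ 0.57,\ 0.467\quad\text{for}\quad q\le6,\ q\le7,\ q\le8,\ q\le9,\ \text{all } q.
\end{equation}

The set $\mathcal V=T/D$ is the vertex set of a tiling of the real hyperbolic plane by $q$-gons and $r$-gons. These alternate around each vertex, $2p$ in all. We regard $f_z$ as a function on $\mathcal V$, namely $f_z(gD)=f_z(\rho(g)o)$. Two vertices are \emph{neighbours} if they share an edge or a finite polygon.

The \emph{edge-neighbours} of $o$ are $u_j$, $j\in\mathbb Z/2p$, in cyclic order, with $u_0=I_1o$ and $u_{2j+1}=J_{j\theta}u_0$. The other neighbours of $o$ are called \emph{far}. Let $\Pi$ be the $n$-gon through $u_1,o,u_0$, and let $\Pi'$ be the $n'$-gon through $u_0,o,u_{-1}$, where $\{n,n'\}=\{q,r\}$. Exchanging $I_2$ and $I_3$ gives coordinates of the same form with $n=r$. The rest of this section applies to both choices of $n$.

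Put $[k]=\sin k\vartheta/\sin\vartheta$. If $n<\infty$, the vertices of $\Pi$ other than $o$ are $v_k=t_ko$ for $1\le k\le n-1$, where $t_k$ is the reflection with polar vector
\[
\bn_k=([k]A,\,-e^{-i\chi}\cos k\vartheta,\,[k]h)=\kappa\bn_1+\ell\,\mathbf p .
\]
Here $\kappa=\cos(k-1)\vartheta$, $\ell=[k-1]$ and $\mathbf p=(cA,s^2e^{-i\chi},ch)\perp\bn_1$. Thus $v_1=u_0$ and $v_{n-1}=u_1$, and $v_k$ is far for $2\le k\le n-2$. Expanding, with $F$ and $G$ evaluated at $\omega$, we find
\begin{equation}\label{eq:gam}
-\langle\bn_k,J_\omega\bn_1\rangle=(2F-1)\kappa+\ell\zeta_\omega,\qquad
\zeta_\omega=2\langle\mathbf p,\mathbf e_\omega\rangle\langle\mathbf e_\omega,\bn_1\rangle,
\end{equation}
where
\begin{equation}\label{eq:zeta}
\begin{gathered}
|\zeta_\omega|^2=4F(h^2\sin^2\omega+s^2G),\qquad |\Im\zeta_\omega|=A\sin\chi\,|\sin2\omega|,\\
c\Re\zeta_\omega=(1+h^2)\sin^2\omega-s^2-G\cos2\vartheta .
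\end{gathered}
\end{equation}
In particular $|\zeta_{-\theta}|^2\ge\Xi$ and $c\Re\zeta_{-\theta}=\Theta>0$.

\subsection{Two criteria for disjointness}

\begin{lem}\label{lem:crit}
Let $u=o+2h\bn$ and $v=o+2k\bn'$ be as in \eqref{eq:H}, with any $h,k>0$. Put $\gamma=-\langle\bn,\bn'\rangle$, $\mu=k/h$ and $R=(\mu+\mu^{-1}-1)/2$. Each of the following conditions implies $H(u)\cap H(v)=\emptyset$.
\begin{enumerate}
\item[(i)] $|\gamma+R|>1+R$.
\item[(ii)] $h=k\ge1$ and $\sqrt3\,|\Im\gamma|-\Re\gamma>3-1/(4h^2)$.
\end{enumerate}
Moreover, (i) holds if $\gamma=g+\zeta$ with $-1\le g\le1$, $\Re\zeta\ge0$ and
\begin{equation}\label{eq:star}
|\zeta|^2>(1-g)\max\{1-g,\ g+\mu+\mu^{-1}\}.
\end{equation}
\end{lem}

\begin{proof}
Put $Z=-\langle u,v\rangle=1+2h^2+2k^2+4hk\gamma$. Let $\lambda=k/(h+k)$ and $\lambda'=h/(h+k)$, and write $\lambda e^{-i\phi}u+\lambda'v=(\mathbf y,y_3)$. For $z\in H(u)\cap H(v)$, the product of $z$ with this vector has modulus at most $1$, so $|y_3|-|\mathbf y|\le1$. Hence it is enough to have $|y_3|\ge1$ and $(|y_3|-1)^2>|\mathbf y|^2$. The second inequality reads
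\begin{equation}\label{eq:sep}
1+\lambda\lambda'\big(\Re(e^{-i\phi}Z)-1\big)>|y_3| .
\end{equation}
In case (ii) take $\phi=\pm2\pi/3$. Then $|y_3|=(1+2h^2)/2>1$, and \eqref{eq:sep} is the hypothesis.

In case (i) put $Z_0=(1+2h^2)(1+2k^2)/(1+2hk)$. Then $|y_3|\le1+2hk-\lambda\lambda'Z_0(1-\cos\phi)$. With $\phi=\arg(Z-Z_0)$, inequality \eqref{eq:sep} therefore follows from
\[
|\gamma+R'|>1+R',\qquad R'=\frac12+\frac{(k-h)^2}{1+2hk}\le R .
\]
This follows from (i). For fixed $h,k$ the possible values of $\gamma$ fill a disk. Those with $|\gamma+R'|>1+R'$ form a connected set, on which $|y_3|\ne1$. This set contains a real $\gamma>1$, where $y_3=1+2hk$. So $|y_3|>1$ throughout.

For the last statement, use $|\gamma+R|^2\ge(g+R)^2+|\zeta|^2$ if $g\ge-R$, and $|\gamma+R|\ge|\zeta|+g+R$ otherwise.
\end{proof}

\begin{lem}\label{lem:mirr}
Let $t,t'$ be reflections whose mirrors $m,m'$ do not meet in $\hc$. Let $u\in m'$ and $u'\in m$ be interior points with $d(u,u')<d(u,m)+d(u',m')$. If $f_z(tu)\le f_z(u)$ and $f_z(t'u')\le f_z(u')$, then $z\in m\cap m'$.
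\end{lem}

\begin{proof}
Put $\delta=d(u,m)$ and $\delta'=d(u',m')$. Choose the polar vector $\bn$ of $m$ with $\langle u,\bn\rangle=-\sinh\delta$. The foot of $u$ on $m$ is $\hat u=(u+\bn\sinh\delta)/\cosh\delta$. The first inequality says that $z$ is orthogonal to $N=\bn+\sigma\hat u$ for some $\sigma$ with $\Re\sigma\ge0$ and $|\sigma|\le1$. Define $N'$ and $\sigma'$ likewise.

The form is positive semidefinite on $z^\perp$, so
\[
|\langle N,N'\rangle|\le\sqrt{(1-|\sigma|^2)(1-|\sigma'|^2)}\le1-|\sigma\sigma'| .
\]
On the other hand $u\perp\bn'$ and $u'\perp\bn$, so
\begin{align*}
|\langle N,N'\rangle|&\ge|1+\sigma\tanh\delta|\,|1+\sigma'\tanh\delta'|-\frac{|\sigma\sigma'|\cosh d(u,u')}{\cosh\delta\cosh\delta'}\\
&\ge1-|\sigma\sigma'|+|\sigma\sigma'|\,\frac{\cosh(\delta+\delta')-\cosh d(u,u')}{\cosh\delta\cosh\delta'} .
\end{align*}
Hence $\sigma\sigma'=0$ and $|\sigma|=|\sigma'|$, so both vanish.
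\end{proof}

\subsection{Intersections of the half-spaces}
In this subsection $J_\omega$ denotes a reflection of $D$ other than $I_3$, with $|\omega|\le\pi/2$.

\begin{lem}\label{lem:even}
$H(u_1)\cap H(J_\omega u_0)=\emptyset$.
\end{lem}

\begin{proof}
Here $\mu=1$, $\Re\gamma=2(1+h^2)\sin^2\omega-1$ and $|\Im\gamma|=2cA\sin\chi\,|\sin2\omega|$. Condition (i) of Lemma \ref{lem:crit} reads $\mathcal A:=|\gamma|^2+\Re\gamma-2>0$. Since $2cA\le1+h^2$, $\mathcal A$ is a convex function of $\sin^2\omega$, and it equals $-2$ at $0$. So once it is positive, it stays positive.

Let $|\omega|=\theta$, and put $Y=(h^2-1)S\ge a-b/2-2aS$. By \eqref{eq:zeta},
\begin{align*}
\tfrac14(\Im\gamma)^2&=4(1-a)(1-b)(h^2S+ab)-\Theta^2\\
&=4S(1-S)+Y(4-4S-2a-2b)-Y^2-4Sab-(a-b)^2,\\
\mathcal A&=12S-2+Y(14-8a-8b)-16Sab-4(a-b)^2 .
\end{align*}

Suppose $p\le7$, so that $S>1/6$. Inserting the lower bound for $Y$ gives an expression decreasing in $b$. Putting $b=a$ we get
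\[
\mathcal A\ge4S(1-a)(3-4a)-2+7a-8a^2 .
\]
This exceeds $a(7-16a)/3\ge0$ when $q\ge5$, and it equals $2S-1/2>0$ when $q=4$.

Suppose $p=8$ or $9$. Then $Y\ge a/5$, so $4Sab+(a-b)^2\le a^2\le5SY$. If $Y\ge1/10$, then $\mathcal A\ge12S-2+(14-36S)Y>0$.

If $Y\le1/10$ we use condition (ii). Put $B=7/4+4S$, so that $2.2<B<2.34$. Then
\[
3(\Im\gamma)^2\ge48S(1-S)+22.8\,Y,\qquad
\Big(3+\Re\gamma-\frac1{4h^2}\Big)^2\le(B+4.2\,Y)^2\le B^2+21.5\,Y .
\]
Also $48S(1-S)>B^2$: the values are $6>5.46$ for $p=8$ and $4.95>4.92$ for $p=9$. So (ii) holds for $|\omega|=\theta$, and there $|\Im\gamma|>2.2/\sqrt3$. For $|\omega|=2\theta$, $|\Im\gamma|$ is multiplied by $2\cos2\theta\ge\sqrt2$ and exceeds $3/2$. Hence (i) holds for $|\omega|\ge2\theta$.
\end{proof}

\begin{lem}\label{lem:faredge}
If $3\le k\le n-2$, then $H(v_k)\cap H(J_\omega u_0)=\emptyset$.
\end{lem}

\begin{proof}
Here $n\ge5$, $\mu=[k]=c\ell+\kappa$, $\ell\ge2c$, and $\gamma$ is given by \eqref{eq:gam}. We verify condition (i) of Lemma \ref{lem:crit}.

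\emph{The case $\omega=-\theta$.} Put $g=\lambda\kappa$, where $\lambda=2F(-\theta)-1\in[1-2a,1]$. It is enough to show that the right side of \eqref{eq:star} is less than $\Xi\ell^2$. We use the following upper bounds. Since $q\le n$, all of them are smaller than $\Xi$ by \eqref{eq:Xi}.
\[
\begin{array}{c|cccc}
n&7&8&9&\ge10\\\hline
\frac14(s+1/c)^2&0.60&0.54&0.50&0.463\\[2pt]
\frac14\big((1+[2]+[2]^{-1})/[3]\big)^2&0.56&0.50&0.46&0.43\\[2pt]
([3]+\frac12)/[3]^2&0.55&0.51&0.48&0.46
\end{array}
\]

(a) Let $\kappa<0$, so $n\ge7$. First,
\begin{equation}\label{eq:23}
1-\kappa=\ell s\tan\frac{(k-1)\vartheta}2\le\ell s\cot\frac{3\vartheta}2<\frac{2\ell}3,
\end{equation}
and $4/9<\Xi$. Next, $(1-g)(g+\mu+\mu^{-1})\le\frac14(1+\mu+\mu^{-1})^2$. With $t=\kappa/\ell\in[-s\cot3\vartheta,0]$ we have
\[
(1+\mu+\mu^{-1})/\ell=\sqrt{s^2+t^2}+2t+1/(c+t).
\]
This is convex in $t$, and its values at the endpoints give the first two rows of the table.

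(b) Let $\kappa\ge0$ and $q\le6$. The right side of \eqref{eq:star} is at most $\mu+\mu^{-1}$. For $k=3$ we have $\mu=\ell^2-1$ and $2.6<\ell^2<4$, so $\mu+\mu^{-1}<0.86\,\ell^2$. For $k\ge4$ we have $\ell\ge2$ and $\mu\le\ell+1$, so $\mu+\mu^{-1}\le\ell+4/3<0.86\,\ell^2$.

(c) Let $\kappa\ge0$ and $q\ge7$, so $\lambda>0.62$. For $k=3$ we have $g\ge(1-2a)^2$. The right side of \eqref{eq:star} is then at most
\[
4a(1-a)(\ell^2+\mu^{-1})<4a(1-a)(3/2-a)\ell^2\le\Xi\ell^2 .
\]
For $k\ge4$ we have $\ell\ge[3]>2.24$ and $\mu\ge c\ell>2$. The right side is at most
\[
(1-\lambda\kappa)\big(\ell+\tfrac12+(1+\lambda)\kappa\big)\le\ell+\tfrac12,
\]
because $\lambda(\ell+\frac12)\ge1+\lambda$. Now use the third row of the table.

\emph{Other values of $\omega$.} We first check that $\Re\gamma\ge-R$ for $\omega=-\theta$. This is clear if $\kappa\ge-1/2$. Otherwise $n\ge10$, $R>0.71$ and $\ell/c>2.75$. Then \eqref{eq:Th} gives
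\[
\Re\gamma\ge2s^2-1+2.75\,(S_9-s^2/2)>-0.68 .
\]
For general $\omega$, \eqref{eq:gam} and \eqref{eq:zeta} give
\[
\Re\gamma=\big([k+1]F(\omega)+\ell(1+h^2)\sin^2\omega\big)/c-[k],
\]
which is smallest at $\omega=-\theta$. If $|\sin2\omega|\ge\sin2\theta$, then $|\Im\gamma|$ is no smaller than at $-\theta$ either, and (i) follows.

Otherwise $p\ge4$ and $|\omega|\ge(\pi-\theta)/2$, with $|\omega|=\pi/2$ if $p=4$. Then $G(\omega)\le0$, and $(1+h^2)\sin^2\omega\ge3/2$ by \eqref{eq:hb}. Hence $\Re\gamma\ge-1+2(3/2-s^2)>1$, and (i) holds.
\end{proof}

We mark the corresponding objects for $\Pi'$ with a prime, so that $v_1'=u_0$.

\begin{lem}\label{lem:adj}
If $v_k$ and $v'_l$ are far and $z\in H(v_k)\cap H(v_l')$, then $f_z(u_0)<f_z(o)$.
\end{lem}

\begin{proof}
Suppose not. Since $I_1$ exchanges $o$ and $u_0$, we also have $I_1z\in H(v_{n+1-k})\cap H(v'_{n'+1-l})$. If $k=2$ or $l=2$, this contradicts Lemma \ref{lem:even} or Lemma \ref{lem:faredge}. So $k,l\ge3$ and $q\ge5$.

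Replacing $z$ by $I_1z$ exchanges $[k]$ with $\ell=[k-1]$, and $[l]'$ with $\ell'=[l-1]'$. So we may assume $\ell\ell'\ge[k][l]'$. By symmetry we may also assume $\mu=[k]/[l]'\ge1$. We have $\gamma=g+\zeta$ with $g=-\kappa\kappa'$ and $\zeta=\ell\ell'\zeta_{-\theta}/(2c')$. Thus $\Re\zeta>0$ and $|\zeta|\ge\ell\ell'\sqrt E$.

Let $[\cdot]_q$ refer to $n=q$. By \eqref{eq:Eb}, $[2]_q[3]_q\sqrt E>1.6$; the lower bounds for $q=5,\dots,9$ and $q\ge10$ are $1.65$, $1.93$, $2.0$, $1.98$, $1.9$, $1.7$. Hence also $[2]_q^2\sqrt E>1.06$. Now
\[
\ell\ell'\ge\sqrt{\ell[k]\,\ell'[l]'}\ge[2]_q[3]_q,\qquad \ell\ell'\ge[k][l]'\ge\mu\,[2]_q^2 .
\]
The first bound for $\mu\le1.55$, and the second for $\mu\ge1.55$, give $2|\zeta|>1+\mu+\mu^{-1}$. This proves \eqref{eq:star} if $g\ge-1/2$.

Let $g<-1/2$. If $\kappa,\kappa'>1/2$, then $[k]>\ell$ and $[l]'>\ell'$, contrary to our assumption. So $\kappa,\kappa'<0$ and $\ell'\ge2$. By \eqref{eq:23}, $1-g<2\ell/3<2\ell\sqrt{S_9}\le|\zeta|$. So \eqref{eq:star} holds again, and the two half-spaces are disjoint.
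\end{proof}

\begin{lem}\label{lem:cap}
Put $\varrho=h/A$. Let $v_k$ be far, let $z\in H(v_k)$, and suppose $f_z(u_0),f_z(u_1)\ge f_z(o)$. Then $3\Re x\ge\varrho(2+|x|^2)$. If $n=4$, then $\Re x\ge\varrho$.
\end{lem}

\begin{proof}
Applying $I_3$ if necessary, assume $\psi=k\vartheta\le\pi/2$. Put $w_j=\langle z,\bn_j\rangle$, $\xi_1=c\sin\psi$ and $\xi_2=s\cos\psi$. Combining $\Re w_k\ge[k]h|w_k|^2$ with $\Re w_1\le h|w_1|^2$ gives
\[
(\xi_1-\xi_2)\Re(Ax-h)\ge h\big(\xi_1|w_k|^2-\xi_2|w_1|^2\big).
\]
This settles $n=4$, where $\xi_2=0$. In general $|w_1\sin\psi-sw_k|=(\xi_1-\xi_2)|y|$. Under this constraint the last bracket is at least
\[
-\frac{\xi_1\xi_2(\xi_1-\xi_2)^2|y|^2}{\xi_1\sin^2\psi-\xi_2s^2}.
\]
The denominator is at least $\xi_1^3-\xi_2^3\ge3\xi_1\xi_2(\xi_1-\xi_2)$. So $A\Re x\ge h(1-|y|^2/3)$, and $|y|^2\le1-|x|^2$ finishes the proof.
\end{proof}

Let $\cX$ be the $D$-orbit of the points of $S^3$ where $m_1$ meets a mirror of $D$. Given $z$, call a vertex $v$ \emph{low} if $f_z(v)\le f_z(o)$.

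\begin{prop}\label{prop:link}
Let $z\in\overline{\hc}$. If $z\in S^3$, assume $p<r$.
\begin{enumerate}
\item[(A)] If two low edge-neighbours $u_i\ne u_j$ lie on no common finite polygon, then $i-j$ is odd and $z\in\cX$.
\item[(B)] If a far vertex of a polygon $P\ni o$ and an edge-neighbour $u_j\notin P$ are low, then $f_z(u_i)<f_z(u_j)$ for some edge-neighbour $u_i\in P$.
\item[(C)] If far vertices of two different polygons through $o$ are low, then $f_z(u_i)<f_z(o)$ for some $i$.
\end{enumerate}
\end{prop}

\begin{proof}
(A) Lemma \ref{lem:even} excludes even $i-j$. Otherwise we may take the pair to be $u_0,Ju_0$ for a reflection $J\in D$, whose mirror misses $m_1$ in $\hc$ by Lemma \ref{lem:par}. By convexity, the midpoint of $z$ and $Jz$ lies in $H(u_0)$ and on the mirror of $J$. So it lies on $m_1\cap S^3$, and then it equals $z$.

Before proving (B) and (C), we note that \emph{the mirror of $t_k$, for $v_k$ far, misses $L_\omega$ in $\hc$, and in $\overline{\hc}$ if $p<r$}. Indeed,
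\begin{align*}
|\langle\bn_2,\mathbf e_\omega\rangle|^2&=C\sin^2\omega+(1-2G(\omega))(1-2s^2)\\
&\ge CS+(1-2a)(1-2b)\ \ge\ 1+(S-b)(3-4a).
\end{align*}
The same bound holds for $\bn_{n-2}=I_3\bn_2$. Now $|\langle\bn_k,\mathbf e_\omega\rangle|^2$ is a trigonometric polynomial of degree one in $2k\vartheta$, and it is less than $1$ at $k=0$. So the bound holds for all $2\le k\le n-2$.

(B) By symmetry the two vertices are $v_k$ and $J_\omega u_0$, and $k=2$ by Lemma \ref{lem:faredge}. Apply Lemma \ref{lem:mirr} with $t=t_2$, $t'=J_\omega$, $u=o$ and $u'=u_0$. Its hypothesis holds because $\sinh\frac12d(o,u_0)=h$, while the two distances to the mirrors have hyperbolic sines $2ch>h$ and $2h\sqrt{F(\omega)}>h$. We get $f_z(u_0)<f_z(J_\omega u_0)$.

(C) Let the first vertex be $v_k\in\Pi$. Suppose first that the second polygon is $J_\omega\Pi$. Apply Lemma \ref{lem:mirr} with $t=t_k$, $t'=J_\omega$, $u=o$ and $u'=o_2$. Here $\sinh d(o,o_2)=h/s$, and the two distances $\delta,\delta'$ to the mirrors satisfy
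\[
\sinh(\delta+\delta')>2\sinh\delta\sinh\delta'\ge(4ch\sin\theta)\,h/s\ge h/s .
\]
The last step uses \eqref{eq:hb} and the fact that $n=4$ forces $p\le4$. We get $f_z(o_2)<f_z(J_\omega o_2)$. Exchanging the two polygons gives the opposite inequality, so this case does not occur.

If the polygons share an edge, use Lemma \ref{lem:adj}.

In the remaining case, the centres of the polygons lie in the unit directions $(1,0)$ and $e^{i\phi}(\cos j\theta,\sin j\theta)$, where $j$ is odd, $3\le|j|\le p$, and $\phi$ is the phase of $o_3$. Put $A'^2=h^2+s'^2$. By \eqref{eq:hb},
\[
2AA'\cos\theta\cos\phi=A^2+A'^2-(1+h^2)S\ge(A^2+A'^2)\cos^2\theta,
\]
so $\cos\phi\ge\cos\theta$. Hence the Euclidean angle between the two directions is at least $2\beta$, with $\beta$ as in the following table. The bounds on $\varrho$ come from \eqref{eq:hb} and omit the case $(p,n)=(3,4)$.
\[
\begin{array}{c|cccccc}
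p&3,4&5&6&7&8&9\\\hline
\beta&60^\circ&52^\circ&3\theta/2&3\theta/2&3\theta/2&3\theta/2\\
\varrho>&0.70&0.82&0.89&0.917&0.933&0.946\\
3\cos\beta/(2+\cos^2\beta)<&0.67&0.78&0.85&0.899&0.927&0.945
\end{array}
\]
Suppose $f_z(u_i)\ge f_z(o)$ for all $i$. Then Lemma \ref{lem:cap} gives $\Re x>\cos\beta$. This also holds for $(p,n)=(3,4)$, where $\Re x\ge\varrho>0.63$. The same applies to the second polygon. So $z$ makes an angle less than $\beta$ with both directions, which is impossible.
\end{proof}

\subsection{The Dirichlet domain}
Let $\cD_v$ be the set of $z\in\overline{\hc}$ for which $v$ is a \emph{local minimum} of $f_z$, meaning that no neighbour of $v$ has a smaller value. The set $\cD=\cD_o$ is star-shaped about $o$, and $\cD_{gD}=\rho(g)\cD$.

\begin{thm}\label{thm:dir}
If $h\ge h_c$, then $\rho$ is discrete and faithful, and $\cD$ is its Dirichlet domain centred at $o$.
\end{thm}

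\begin{proof}
Let $z\in\hc$. Proposition \ref{prop:link} gives the following dichotomy at $o$, and hence at every vertex. If no edge-neighbour is strictly lower than $o$, then any two low neighbours of $o$ are neighbours of each other. If some edge-neighbour is strictly lower, then every low neighbour of $o$ is equal to, or a neighbour of, a strictly lower edge-neighbour.

Let $v$ be a local minimum, and let $Q$ consist of $v$ and its neighbours with the same value. By the dichotomy at $v$, the vertices of $Q$ are pairwise neighbours. By the dichotomy at $v'\in Q$, the vertex $v'$ is a local minimum too, and it defines the same set $Q$. We call $Q$ a \emph{sink} of $z$. It is finite, and all other neighbours of its vertices are strictly higher. So for $z'$ near $z$, the minimizers of $f_{z'}$ on $Q$ form a sink of $z'$. This makes the set $X$ of pairs $(z,Q)$ a Hausdorff space, and $X\to\hc$ a local homeomorphism.

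Along a partial lift of a rectifiable path, the distance from $z$ to its sink changes by at most the length of the path. After translating by the group, the lift therefore stays over a compact subset of $\cD\cap\hc$. Over that set, local sections exist on balls of uniform radius. So paths lift, and $X\to\hc$ is a covering.

The space $X$ is a union of copies of the connected sets $\cD_v\cap\hc$. The copies for the two ends of an edge meet: all neighbours of $o$ are at distance at least $d(o,u_0)$ from $o$, so the midpoint $o'$ of $o$ and $u_0$ lies in $\cD$. Hence $X$ is connected, and every $z\in\hc$ has exactly one sink.

For $z$ near $o$ this sink is $\{o\}$. If $z=\rho(g)o$ is such a point, then $gD$ minimizes $f_z$, so $g\in D$. Thus $\rho$ is discrete and faithful. It follows that each $f_z$ is proper, and its only sink is the set of its global minima.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
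If $W_A$ is not elliptic, use Lemma \ref{lem:par} and Theorem \ref{thm:dir}. Conversely, $W_A$ has infinite order in $T$, so it is not elliptic in a discrete and faithful representation.
\end{proof}

\section{Topology of the ideal boundary of the Dirichlet domain}\label{sec:top}

From now on $n=q<\infty$ and $p<r$. Put $\cD_\infty=\cD\cap S^3$ and $H_j=H(u_j)$. Let $\Sigma$ be the even subgroup, and let $M_h=\Omega/\Sigma$. The action is free, because an element of finite order in $\Sigma$ is conjugate to a rotation $\mathrm{diag}(e^{i\phi},e^{-i\phi})$ of the ball.

\subsection{Pinching a knot}
Let $\xi\in\cX$ lie on $m_1$ and on the mirror of $J\in D$, and put $W=I_1J$. By (A) and (B), the only low neighbours of $o$ at $\xi$ are $Wo=u_0$ and $W^{-1}o=Ju_0$.

Let $z\in\cD_\infty-\cX$. A neighbour with the same value as $o$ cannot have $z$ in its own translate of $\cX$, since the previous remark would then put $z$ in $\cX$. So, as in Theorem \ref{thm:dir}, $o$ lies in a finite sink $Q$. The tiles $\cD_v$ with $v\in Q$ cover a neighbourhood of $z$, also for nearby parameters, so $z\in\Omega$. Conversely, for $z\in\Omega$ the function $f_z$ is proper and has a minimum. Hence $\Omega$ is the orbit of $\cD_\infty-\cX$, and the $M_h$ together form a manifold that submerses onto the parameter interval.

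\begin{prop}\label{prop:pinch}
The manifolds $M_h$, $h_c<h\le h_0$, form a trivial family. For $h$ slightly larger than $h_c$, the manifold $M_{h_c}$ is the complement in $M_h$ of one knot $K_J$ for each reflection $J\in D-\{I_2\}$ such that $I_1J$ is parabolic at $h_c$.

Let $y\in\partial m_1$ be close to that parabolic fixed point. If the short great-circle arc from $y$ to $Jy$ lies in the interior of $\cD_\infty$ except at its ends, then it represents $K_J$.
\end{prop}

\begin{proof}
Let $W=I_1J$ be parabolic at $\xi$ for some parameter, and consider nearby parameters. The vectors $o$, $\bn_1$ and the polar vector of $J$ span a real form of $\mathbb C^{2,1}$, with an orthonormal basis $o',\bn_1,\bn'$. In its orthogonal group, $W$ lies on a one-parameter subgroup $W^t$ depending smoothly on the parameter. The generator acts by $o'\mapsto\lambda\bn_1$ and $\bn_1\mapsto\lambda o'+\lambda'\bn'$, where $|\lambda'|\le|\lambda|$ because $W$ is not elliptic.

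The wall $\partial H_0$ is the zero set of $\Re\big(\langle z,\bn_1\rangle\overline{\langle z,o'\rangle}\big)$. Up to sign, the derivative of this function along the flow is
\[
\lambda\big(|\langle z,o'\rangle|^2+|\langle z,\bn_1\rangle|^2\big)+\lambda'\Re\big(\langle z,\bn'\rangle\overline{\langle z,o'\rangle}\big).
\]
On $S^3$ this vanishes only at a parabolic fixed point of $W$. So $(y,t)\mapsto W^{-t}y$ identifies $(\partial H_0\cap S^3)\times[0,1]$ with the region of $S^3$ between $H_0$ and $JH_0$, except that $\{\xi\}\times[0,1]$ is collapsed when $W$ is parabolic.

Let $\Delta\subset\partial H_0\cap S^3$ be a small disk around $\xi$. The image of $\Delta\times[0,1]$ is a neighbourhood of $\xi$ in $\cD_\infty$, and the only identification on it is by $W$. It gives a solid torus $\Delta\times S^1$ in $M_h$ when $W$ is loxodromic, and a solid torus without its core when $W$ is parabolic.

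Add the missing cores, including, when $r=\infty$, the one for $J=I_2$ at every $h$. We obtain a compact manifold that submerses onto the parameter interval. By Ehresmann's theorem it is a product, compatibly with the cores. This gives the first two statements, with $K_J$ a core.

The core may be taken on the boundary of the real plane above, which is a great circle. In gnomonic coordinates at $\xi$, the region between $H_0$ and $JH_0$ lies between two graphs, and great circles are straight. A straight segment joining the two graphs lies in a vertical plane, so it is unknotted in $\Delta\times[0,1]$. It therefore closes up to a knot isotopic to the core.
\end{proof}

\subsection{A face and a torus}
Let $h>h_c$. We construct an arc that represents $K_{J_\theta}$ and persists up to $h_0$. Put
\[
U=Ax-h,\quad V=ce^{i\chi}y,\quad w=\langle z,\bn_1\rangle=U-V,\quad w'=\langle z,I_3\bn_1\rangle=U+V .
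\]
For $v_k$ far, $f_z(v_k)=|1-2h(\lambda_+w+\lambda_-w')|$, where $\lambda_\pm=[k][k\pm1]/(2c)\ge1$. Expanding the square, $f_z(v_k)^2-1$ equals
\begin{multline*}
\lambda_+(f_z(u_0)^2-1)+\lambda_-(f_z(u_1)^2-1)\\
+4h^2\big((\lambda_+^2-\lambda_+)|w|^2+2\lambda_+\lambda_-\Re w\bar w'+(\lambda_-^2-\lambda_-)|w'|^2\big).
\end{multline*}
Therefore
\begin{equation}\label{eq:free}
f_z(u_0)\ge1,\quad f_z(u_1)>1,\quad \Re w\bar w'\ge0\quad\Longrightarrow\quad z\notin H(v_k).
\end{equation}

\emph{The face.} Let $\cF$ be the hemisphere $\Im w\ge0$ of the sphere $\partial H_0\cap S^3$. Its boundary is $\partial m_1$. Let $\cC$ and $\cC'$ be the parts of $\cF$ covered by the half-spaces of the vertices of $\Pi$ and of $\Pi'$ other than $o,u_0$. If $r=\infty$, put $\cC'=\{o_3\}$. By Proposition \ref{prop:link} and Lemma \ref{lem:adj}, $\cC$ and $\cC'$ are disjoint, and on $\cF^\circ=\cF-(\cC\cup\cC')$ the only low neighbour is $u_0$.

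Each of these half-spaces meets the sphere $\partial H_0\cap S^3$ in a disk. It meets $\partial m_1$ in an arc centred on the direction of $o_2$, respectively $o_3$, as seen from $o'$. So $\cC$ and $\cC'$ are connected and each meets $\partial m_1$ in an arc. In particular the components of $\cF^\circ$ are simply connected.

On $\partial H_0\cap\partial H_1$ write $2hw=1-e^{-i\phi_0}$ and $2hw'=1-e^{-i\phi_1}$. There the equation of $S^3$ becomes
\[
\tfrac C2\big(|w|^2+|w'|^2\big)+(A^2/c^2-1)|V|^2=s^2 .
\]
Since $A\ge c$ by \eqref{eq:hb}, each ray in the sector $0\le\phi_0\le\phi_1<\pi$ contains exactly one solution. These solutions form an arc $\mathfrak c\subset\partial\cC$ from $\partial m_1$ to a point $y^+\in\partial L_0$. By \eqref{eq:free}, one side of $\mathfrak c$ lies in $\cF^\circ$.

Let $\mathfrak l$ be the component of $\partial m_1\cap\cF^\circ$ adjacent to $\mathfrak c$. On $\partial m_1$, the end of $\mathfrak c$ has $\Im x>0$, the centre of $\cC$ has $\Im x=0$, and the centre of $\cC'$ has $\Im x\le0$. So $\mathfrak l$ contains every point of $\partial m_1\cap\cF^\circ$ with $\Im x>0$. Consequently:
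\begin{equation}\label{eq:iso}
\parbox{0.85\textwidth}{Every arc in $\cF^\circ$ that joins a point of $\partial m_1$ with $\Im x>0$ to $y^+$ is isotopic, through arcs in $\cF^\circ$ from $\mathfrak l$ to $y^+$, to a push-off of $\mathfrak c$.}
\end{equation}

\emph{The torus.} Let $\mathbb T=\{e^{i\phi}(\cos\psi,\sin\psi)\}$. On $\mathbb T$ we have $w+h=e^{i\phi}(A\cos\psi-ce^{i\chi}\sin\psi)$. The bracket traces a non-circular ellipse, whose minor semi-axis has square $h^2+\min G<h^2$. Let $\phi_*\in(0,\pi)$ be the phase that makes this axis real, and let $\mathcal R$ be the $D$-invariant circle $\phi=\phi_*$.

On $\mathcal R$ we have $\Re w<0$ and $|\cos\phi_*|<\varrho$. The first inequality shows that $\mathcal R$ misses every $H_j$. The second, with Lemma \ref{lem:cap}, shows that it misses the half-spaces of far vertices. On $\mathbb T-\mathcal R$ we use the coordinates $\phi_*-\pi<\phi<\phi_*$ and $\psi\in\mathbb R/2\pi\mathbb Z$.

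The trace on $\mathbb T$ of the half-space of a neighbour is connected, because its mirror meets $L_\psi$ for an interval of values of $\psi$. By Lemma \ref{lem:par} and the statement on mirrors in the proof of Proposition \ref{prop:link}:
\begin{equation}\label{eq:trace}
\parbox{0.85\textwidth}{The traces that meet the segment $\psi=j\theta$ belong to the polygon through $u_j,o,u_{j+1}$, and they meet that segment in concentric arcs.}
\end{equation}
On $\psi=0$ the largest of these arcs ends at $y^+$, by \eqref{eq:free}.

\emph{The arc.} Define $\mathfrak a_h$ as follows. Start on $\mathfrak l$ and run parallel to $\mathfrak c$, just inside $\cD_\infty$, until near $y^+$. Turn about $\partial L_0$ into the strip $0<\psi\le\theta$ of $\mathbb T$. Run beside $\partial L_0$ with $\phi$ increasing until just below $\mathcal R$, and then parallel to $\mathcal R$ to $\partial L_\theta$.

It remains to specify the turn. At $y^+$, where $\phi_0=\phi_1$, the arc $\mathfrak c$ has normal direction $\arg V=\pi/2-\phi_0$, and the strip has $\arg V=\chi+\arg x$. Here $0<\arg x<\arg U=(\pi-\phi_0)/2$. So the difference of the two directions lies in $(-\pi/2,\pi)$, and we turn through this angle.

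The arc $\mathfrak a_h$ varies continuously with $h$. It embeds in the quotient by the full triangle group, and its preimage in $M_h$ is a knot $K_h$.

If $q=r$ and $p\ge4$, an antiholomorphic involution $\iota$ commutes with $I_1$ and exchanges $I_2$ and $I_3$. The arc $\iota\mathfrak a_h$ gives a second knot $K_h'$. It is disjoint from $K_h$. Indeed $\iota$ exchanges the two hemispheres of $\partial H_0\cap S^3$ and the two ends of $\mathfrak l$. It also reverses $\phi$, and the trace of $H_1$ separates the top of the strip from the bottom.

\subsection{The arc near the critical parameter}
For $h$ slightly larger than $h_c$, let $\psi_*<\theta$ be the first positive zero of $G$. The part of $\cF\cap\mathbb T$ with $0\le\psi\le\psi_*$ is an arc $\mathfrak u$. It joins $y^+$ to a point $y_*\in\partial m_1$ close to the fixed point $\xi$ of $W_A$ at $h_c$, and $\Im x>0$ at $y_*$.

\begin{lem}\label{lem:upper}
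For $h$ slightly larger than $h_c$, the arc $\mathfrak u-\{y^+\}$ lies in $\cF^\circ$.
\end{lem}

\begin{proof}
It misses $\cC'$ by \eqref{eq:trace}, so it suffices to verify the hypotheses of \eqref{eq:free}. Put $Ae^{i\chi}=\alpha+i\beta$ and $I=\sqrt{G(C-h^2G)}$, so that $I\ge\sqrt{G(1+h^2)}$. On $\mathfrak u$ we have
\[
|w|^2=\frac GC,\qquad \Im w=\frac IC,\qquad V=(w+h)\,\frac{c\sin\psi\cos\psi}{h^2+G}\,(\alpha-c\tan\psi+i\beta).
\]
Hence
\begin{align*}
\Re\bar wV&=\frac{c\sin\psi\cos\psi}{C(h^2+G)}\Big((1+h^2)G(\alpha-c\tan\psi)+h\beta I\Big),\\
h^2|w'|^2-h\Re w'&=\frac{2h^2c\sin\psi\cos\psi}{h^2+G}\Big(c(C+G)\tan\psi+\frac{\beta I}h-\alpha F\Big).
\end{align*}
Since $\Re w\bar w'=|w|^2+2\Re\bar wV$ and $\alpha\ge0$, it is enough to show that
\begin{equation}\label{eq:U}
\frac{h\beta}{\sqrt{1+h^2}}>c\sqrt G\tan\psi,\qquad c(C+G)\tan\psi+\frac{\beta I}h>\alpha F .
\end{equation}
By continuity, we need only prove these strict inequalities for $h=h_c$ and $0\le\psi\le\theta$.

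At $h_c$ we have $\alpha=b/(2c\sin2\theta)\le s/\sqrt3$, because $\tan\vartheta\le\frac2{\sqrt3}\sin2\theta$. Also $h^2\ge1/3$, so $\beta>1/\sqrt3$. Moreover $G=2\nu\sin(\theta-\psi)\sin(\psi+\theta')$ with $\theta\le\theta'\le2\theta$. Thus $\sqrt G$ is concave on $[0,\theta]$, and
\[
s(1-\psi/\theta)\le\sqrt G\le s\sqrt{1-\sin^2\psi/S}\le s\sqrt{1-\tfrac43\sin^2\psi}.
\]
The upper bound gives $c\sqrt G\tan\psi\le cs/\sqrt3\le1/(2\sqrt3)$, which proves the first inequality. By the lower bound, the left side of the second exceeds
\[
c\psi+\beta s(1-\psi/\theta)\ge\min(c\theta,\beta s)\ge s/\sqrt3\ge\alpha F.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:knot}
$M_{h_c}$ is homeomorphic to $M_{h_0}-K_{h_0}$ if $q<r$ or $p=3$. It is homeomorphic to $M_{h_0}-(K_{h_0}\cup K'_{h_0})$ otherwise.
\end{prop}

\begin{proof}
Let $h$ be slightly larger than $h_c$. Let $\mathfrak s\subset\mathbb T$ be the segment with constant $\phi$ from $y_*$ to $\partial L_\theta$. Near $\xi$ only $H_0$ and $J_\theta H_0$ matter, so by \eqref{eq:trace} the set $\mathfrak s-\{y_*\}$ is interior to $\cD_\infty$.

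Consider the rectangle in $\mathbb T$ bounded by $\mathfrak u\cup\mathfrak s$, by $\mathcal R$, and by the segments $\psi=0$ and $\psi=\theta$. The arcs in \eqref{eq:trace} on $\psi=\theta$ are centred at a point with $\phi\le0$, while $\phi>0$ on $\mathfrak s$. Together with Lemma \ref{lem:upper}, this shows that no trace meets the boundary of the rectangle, except those of $H_0$ along $\mathfrak u$ and of $H_1$ at $y^+$. Every trace is connected and has points outside the rectangle. So the interior of the rectangle is interior to $\cD_\infty$.

By \eqref{eq:iso} we may move the first part of $\mathfrak a_h$ until it is parallel to $\mathfrak u$. By \eqref{eq:U} at $\psi=0$, the normal direction of the strip lies in the half-plane of directions that leave $H_1$. So this move reduces the turn about $\partial L_0$ to zero. Next push the second part of $\mathfrak a_h$ down the rectangle until it is parallel to $\mathfrak u\cup\mathfrak s$. The arc now runs along $\mathfrak u$ and back, so it retracts to $\mathfrak s$. Since $\mathfrak s\cup J_\theta\mathfrak s$ is a great-circle arc, Proposition \ref{prop:pinch} shows that $K_h$ is isotopic to $K_{J_\theta}$.

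If $q=r$ and $p\ge4$, apply $\iota$ to this isotopy. The two isotopies are disjoint, for the same reason as the two arcs. Their ends on $\mathfrak l$ do not collide, because $\Im x>0$ at $y_*$ and $\Im x<0$ at $\iota y_*$. Finally, use Proposition \ref{prop:pinch} and isotopy extension to pass from $h$ to $h_0$.
\end{proof}

\section{3-manifold at infinity of $\Delta_{p,q,r;\infty}$}\label{sec:mfd}

Let $h=h_0$. The map $(\mathbf u,\mathbf v)\mapsto[\mathbf u+i\mathbf v]$ identifies the unit tangent bundle of $\mathbf H^2_{\mathbb R}$ with $\Omega$. So $M_{h_0}=T^1\mathcal O$, where $\mathcal O$ is the double of the triangle $oo_2o_3$. The boundary of a complexified real line consists of the vectors tangent to that line. The circle $\mathcal R$ is the fibre over $o$, and the second part of $\mathfrak a_{h_0}$ consists of vectors pointing away from $o$.

\begin{lem}\label{lem:radial}
Up to isotopy, $\mathfrak a_{h_0}$ consists of three pieces. The first is formed by the vectors pointing to $o_2$ along an arc in the triangle from $m_1$ to $L_0$. The second runs beside the vectors tangent to the side $oo_2$, and turns about them by less than $\pi$. The third is formed by the vectors pointing away from $o$ along an arc from $L_0$ to $L_\theta$.
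\end{lem}

\begin{proof}
Use ball coordinates centred at $o'$. Each real line through $o_2$ between $L_0$ and $m_1$ gives a point $z=o_2+i\mathbf d$ of $\cF$, where $\mathbf d$ is real and parallel to the line. This point is a vector pointing to $o_2$, based between $o_2$ and the line $ou_0$. These points form an arc from $y^+$ to a point of $\partial m_1$ with $\Im x>0$.

Away from $y^+$ we have $w/w'\in[0,1)$ on this arc, so it misses $\cC$ by \eqref{eq:free}. Put $\delta=d(o,o')$. A vertex $v\in\Pi'-\{o,u_0\}$ lies on the other side of the line $ou_0$ from $o_2$. Since $o+u_0=2o'\cosh\delta$, in the present coordinates we have
\[
f_z(v)\ge|\langle\Re z,v\rangle|\ge\cosh d(o',v)\ge\frac{\cosh2\delta}{\cosh\delta}>\sqrt{\cosh2\delta}\ge f_z(o).
\]
So the arc misses $\cC'$ as well, and \eqref{eq:iso} applies. The normal direction at $y^+$ moves from $\pi/2-\phi_0$ to $(\pi-\phi_0)/2$, so the turn stays smaller than $\pi$.
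\end{proof}

\begin{prop}\label{prop:hopf}
$M_{h_0}$ is the filling of $C(3,1)=\Lambda_1\cup\Lambda_2\cup\Lambda_3$ with slopes $p-1$, $q-1$, $r-1$, where $\Lambda_3$ is left unfilled if $r=\infty$. The knot $K_{h_0}$ sits at the overlap of $\Lambda_1$ and $\Lambda_2$ in the position described in Lemma \ref{lem:blow}. When $K'_{h_0}$ is defined, it sits in the same way at the overlap of $\Lambda_3$ and $\Lambda_1$.
\end{prop}

\begin{proof}
Identify the underlying sphere of $\mathcal O$ with $\mathbb{CP}^1$, so that the sides of the triangle form $\mathbb{RP}^1$. Let $\Phi$ be a real cubic form vanishing at the three vertices. For $z\in S^3\subset\mathbb C^2$, let $\mathsf v(z)$ be the tangent vector at $[z]$ given by $\det(z,\dot z)=1$.

The map $z\mapsto\Phi(z)\mathsf v(z)$ is homogeneous of degree one. It identifies the complement of three Hopf fibres $\Lambda_j$ with the circle bundle of tangent directions over the thrice-punctured sphere, preserving the orientations of base and fibre. The circle $Z=S^3\cap\mathbb R^2$ goes to the vectors tangent to the sides. The meridian $\mathfrak m$ of $\Lambda_j$ goes to a loop of radial vectors.

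At a cone point of order $k$, the filling that gives $T^1\mathcal O$ kills $k\mathfrak m$ minus the fibre. In the complex orientation of $S^3$ the fibre has slope $1$, so the filling slope is $1-k$.

Parametrize $Z$ by $\mathbf z_\sigma=(\cos\sigma,\sin\sigma)$. Its normal plane is $i\mathbb R^2$, and the Hopf fibre through $\mathbf z_\sigma$ has direction $i\mathbf z_\sigma$, of angle $\sigma$. We may take the three fibres through $\sigma=0,2\pi/3,4\pi/3$. They bound ribbons over $[\sigma,\sigma+\pi]$ with constant angle $\sigma$. Measuring angles in the negative sense, they form $C(3,1)$. The product of the linking numbers must then be $-1$, so the orientation of Section \ref{sub:chain} is opposite to the complex one. The slopes become $k-1$.

The fibres cut $Z$ into six arcs, on which the vectors point alternately forwards and backwards around the triangle. The overlaps are three alternate arcs. Composing with $z\mapsto-z$ if necessary, we may assume that they point in the direction $o\to o_2\to o_3$.

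By Lemma \ref{lem:radial}, $K_{h_0}$ bounds a ribbon along the slightly extended overlap over the side $oo_2$. Take normal coordinates $(\eta,\varphi)$ along this arc, where $\eta$ is the displacement to the left and $\varphi$ is the counterclockwise rotation of the vector. The ribbon has slope $\varphi/\eta>0$ where the vectors point away from $o$, and $\varphi/\eta<0$ where they point to $o_2$. In between it passes once through the fibre direction $\eta=0$.

In the Hopf model the $\eta$- and $\varphi$-axes are $i\mathbf z_{\sigma+\pi/2}$ and $i\mathbf z_\sigma$. So, as $\sigma$ increases, the angle of the ribbon relative to the fibre decreases once through zero. The same holds for a ribbon whose angle is constant and lies between the values of $\sigma$ at the two ends of the overlap. This is the position in Lemma \ref{lem:blow}.

At $h_0$ the involution $\iota$ acts by a reflection of the triangle followed by reversal of vectors. So $K'_{h_0}$ has the same description along the side from $o_3$ to $o$.
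\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Suppose $q<r$ or $p=3$. By Propositions \ref{prop:knot} and \ref{prop:hopf} and Lemma \ref{lem:blow},
\begin{equation}\label{eq:four}
M_{h_c}=C(4,1)(p-2,\ *,\ q-2,\ r-1),
\end{equation}
where the components are $\Lambda_1,K,\Lambda_2,\Lambda_3$. Blow up $p-3$ more times with slope $-1$, always at the overlap of $\Lambda_1$ on the side of $K$. We obtain $C(p+1,1)$, in which $\Lambda_1$ has slope $1$. The new components, counted from $\Lambda_1$, have slopes $-1,-2,\dots,-2$. Blowing down $\Lambda_1$ gives
\[
C(p,0)(-2,\dots,-2,\ *,\ q-2,\ r-2).
\]
A symmetry of $C_p$ reverses the cyclic order, so this is the first formula.

If $q=r$ and $p\ge4$, we get instead $M_{h_c}=C(5,1)(p-3,*,q-2,q-2,*)$. Blowing up $p-4$ times in the same place, and then blowing down $\Lambda_1$, gives the second formula.
\end{proof}

\section{The conjectural picture revisited}\label{sec:picture}

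\begin{cor}
Conjecture \ref{conj:MXX} holds, with $N_p=C_p(*,*,*,-2,\dots,-2)$.
\end{cor}

\begin{proof}
For (i), Theorem \ref{thm:mfd} covers $4\le q<\infty$. The case $q=3$ is in \cite{DF,PW,Ac}, and $q=\infty$ is in \cite{MX21}.

For (ii), by Theorem \ref{thm:mfd} it remains only to show that $N_p$ is hyperbolic. The moves after \eqref{eq:four} show that $N_p=C(4,1)(p-2,*,*,*)$, and $C(4,1)$ is the link $8^4_2$. By \cite[Theorem 3.5]{MPR}, filling one cusp of its complement gives a hyperbolic manifold unless the slope is $\infty,0,1$ or $2$, in the orientation in which slope $-1$ gives the magic manifold. Our orientation is the opposite one, since $N_3$ is the magic manifold. So every slope $p-2\ge1$ gives a hyperbolic manifold.
\end{proof}

The bound $p\le9$ in Theorem \ref{thm:disc} is sharp as a bound valid for all $q$ and $r$. In $\Delta_{p,\infty,\infty;\infty}$ the trace of $W_B$ is $-3+2\cos2\theta\pm4i\sin2\theta$. Goldman's discriminant \cite[Theorem 6.2.4]{Go} of this trace is $16(\cos2\theta-1)^3(9\cos2\theta-7)$, which is negative for $p\ge10$. So $W_B$ is elliptic there, although $W_A$ is not.

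Two questions are left open here. For the six groups $\Delta_{p,p,p;\infty}$ with $4\le p\le9$, Theorem \ref{thm:disc} gives discreteness, but $I_2I_1I_3I_1$ is a third accidental parabolic and we have not located its knot. For $10\le p\le13$, $W_A$ still becomes elliptic before $W_B$ for some $q$ and $r$ \cite{SchICM}, and our estimates do not cover those groups.

\end{document}
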